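\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\br}{\bar r}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Av}{Av}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}

\title{Stability of scroll waves in reaction-diffusion systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a spectrally stable straight scroll wave in $\IR^3$ is nonlinearly stable: a solution which starts uniformly close to it stays uniformly close for all time. The perturbation may be merely bounded. If it decays in the direction of the axis, then the solution converges uniformly back to the scroll wave.

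The obstacle is that the filament of the wave can bend and twist, so that there is no spectral gap even in exponentially weighted norms. We treat the far field in the way Bamler treats a hyperbolic cusp under Ricci flow, and we control the filament by the estimates of Koch and Lamm. This also justifies a law of motion for the filament on unbounded time intervals.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the result}

Our subject is the reaction-diffusion system
\begin{equation}\label{eq:RD}
u_t=D\Delta u+f(u),\qquad (x,z)\in\IR^2\times\IR,\quad u\in\IR^N,
\end{equation}
where $D$ is a positive diagonal matrix and $f$ is smooth. A \emph{straight scroll wave} is an Archimedean spiral wave $u_*(x,t)$, viewed as a solution which does not depend on $z$. Subsection \ref{ss:scroll} defines this notion and that of spectral stability.

\begin{Theorem}\label{Thm:main}
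For every spectrally stable straight scroll wave $u_*$ there are constants $\eps_0,\eta>0$ and $C<\infty$ with the following property. If $u_0$ is continuous and
\[ \eps=\|u_0-u_*(\cdot,0)\|_{L^\infty(\IR^3)}\le\eps_0, \]
then the solution $u$ of \eqref{eq:RD} starting from $u_0$ exists for all time, and:
\begin{enumerate}[(a)]
\item $\|u(t)-u_*(t)\|_{L^\infty(\IR^3)}\le C\eps$ for all $t\ge0$.
\item There is a function $p(z,t)\in\IR^3$ with $|\partial_z^jp|\le C\eps(1+t)^{-j/2}$ for $0\le j\le3$ and
\[ \big|u(x,z,t)-u_*\big((x,t)+p(z,t)\big)\big|\le C\eps(1+t)^{-1}e^{\eta|x|}. \]
For every $t_0\ge0$, it differs on all of $\IR\times[t_0,\infty)$ by at most $C\eps(1+t_0)^{-1/2}$ from a solution of
\begin{equation}\label{eq:fil}
p_t=Bp_{zz}+Q(p_z,p_z).
\end{equation}
The matrix $B$ and the bilinear map $Q$ depend only on the system and on $u_*$, see \eqref{eq:BQ}.
\item If $\sup_x|u_0(x,z)-u_*(x,0)|\to0$ as $|z|\to\infty$, then $\|u(t)-u_*(t)\|_{L^\infty(\IR^3)}\to0$ as $t\to\infty$.
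\end{enumerate}
\end{Theorem}

Nonlinear stability is known for rotating waves in the plane which are \emph{localized}, by work of Beyn and Lorenz \cite{BL}. Beyn and Otten \cite{BO} record the corresponding statement for nonlocalized rotating waves, and for scroll waves in particular, as an open problem. The linear theory of planar spirals is due to Sandstede and Scheel \cite{SS}. It gives nonlinear stability on large discs, with a bound on the basin of attraction which is exponentially small in the radius \cite[\S12.3]{SS}. The closest published results on unbounded domains that we know of are the following. Beck, Nguyen, Sandstede and Zumbrun \cite{BNSZ} proved the stability of one-dimensional sources under localized perturbations. Merely bounded perturbations were treated by de Rijk \cite{dR} for wave trains and by de Rijk and van Winden \cite{dRvW} for planar fronts. In the last two cases the neutral motion is described by one scalar viscous Hamilton--Jacobi equation.

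The third dimension changes the nature of the problem. For a source on the line or a spiral in the plane, the weight $e^{-\eta|x|}$ separates finitely many symmetry eigenvalues from the rest of the spectrum. For a scroll wave each of these eigenvalues is the tip of a curve of spectrum. The core therefore need not come to rest, and it keeps sending disturbances of size $\eps$ into the far field. Moreover, \eqref{eq:fil} is a system whose nonlinearity is critical for bounded data, and in general it has no maximum principle.

Scroll waves were observed by Winfree \cite{Win} in the Belousov--Zhabotinsky reaction, and they are a basic model for arrhythmias in heart muscle. Their theory rests on laws of motion for the filament, which were derived formally by Keener \cite{Kee} and by Biktashev, Holden and Zhang \cite{BHZ}. These laws predict that a straight filament of positive tension is stable. Equation \eqref{eq:fil} is a law of this type for small slopes. Here $(p_1,p_2)$ is minus the displacement of the filament and $p_3$ is its phase, and $B$ acts on $p_1+ip_2$ as a complex number whose real part is the tension. Theorem \ref{Thm:main} confirms the prediction for spectrally stable waves.

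As in \cite{BNSZ,dR,dRvW}, the existence of the wave and its spectral stability are hypotheses, and we do not verify them for a particular $f$. Spectra of scroll waves have been computed numerically in \cite{HH}. We make no claim about scroll rings or uniformly twisted scrolls.

The plan of the proof is taken from Bamler's stability theorem for hyperbolic manifolds with cusps \cite{Bam}. After collecting background material in section \ref{sec:prelim}, we explain this plan in section \ref{sec:outline}. Section \ref{sec:far} deals with the far field and section \ref{sec:fil} with the filament. The two results are combined in section \ref{sec:whole}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Scroll waves}\label{ss:scroll}
We write $X=(x,z)=(X_1,X_2,X_3)$, use polar coordinates $(r,\varphi)$ for $x$, and set
\[ \br=\sqrt{1+r^2},\qquad \|v\|_\eta=\sup e^{-\eta r}|v|,\qquad \|v\|_\infty=\sup|v| . \]
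A function \emph{decays along the axis} if $\sup_x|v(x,z)|\to0$ as $|z|\to\infty$.

A bounded smooth solution $u_*(x,t)=U(r,\varphi-\Omega t)$ of \eqref{eq:RD} with $\Omega\ne0$ is a \emph{straight scroll wave} if, as $r\to\infty$,
\begin{equation}\label{eq:asym}
u_*=u_\infty(\Theta-\omega t)+O(r^{-1}),\qquad \Theta=kr+\Theta_0(r)+m\varphi .
\end{equation}
Here $k\neq0$, $m\in\IZ\setminus\{0\}$, $\omega=m\Omega$, all derivatives of positive order of $\Theta_0$ are $O(r^{-1})$, and $u_\infty(\vartheta)$ is a nonconstant $2\pi$-periodic solution of
\[ k^2Du_\infty''+\omega u_\infty'+f(u_\infty)=0 . \]
The typical case is that $\Theta_0$ is a multiple of $\log r$, see \cite{SS}. The function $u_*$ has period $T=2\pi/|\Omega|$ in time.

By interior estimates all derivatives of $u_*$ are bounded. The remainder in \eqref{eq:asym} solves a linear parabolic system whose right hand side is $O(r^{-1})$ with all derivatives. Hence all derivatives of the remainder are $O(r^{-1})$. In particular $\partial_{x_1}u_*$, $\partial_{x_2}u_*$ and $\partial_tu_*$ are linearly independent at each time.

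Consider the operators
\begin{alignat*}{2}
A(\xi)&=D(k\partial_\vartheta+i\xi_1)^2-(\xi_2^2+\xi_3^2)D+\omega\partial_\vartheta+f'(u_\infty)\quad&&\text{on }L^2(\IR/2\pi\IZ),\\
L(\zeta)&=D\Delta_x-\zeta^2D+\Omega\partial_\varphi+f'(U)&&\text{on }\IR^2 .
\end{alignat*}
We call $u_*$ \emph{spectrally stable} if there are $\theta_0,\eta_0>0$ such that:
\begin{enumerate}[(S1)]
\item For $\xi\in\IR^3$ with $|\xi_1|\le|k|/2$, the spectrum of $A(\xi)$ lies in $\{\re\lambda\le-\theta_0\min\{|\xi|^2,1\}\}$. The only spectrum of $A(0)$ on the imaginary axis is the algebraically simple eigenvalue $0$.
\item The group velocity $c$ is positive. It is defined by the expansion
\begin{equation}\label{eq:disp}
\lambda(\xi)=-ic\xi_1-d_\parallel\xi_1^2-d_\perp(\xi_2^2+\xi_3^2)+O(|\xi|^3)
\end{equation}
of the eigenvalue of $A(\xi)$ near $0$.
\item Admit only eigenfunctions and generalized eigenfunctions which are $O(e^{\eta_0r})$. Then for $\zeta\in\IR$ all eigenvalues of $L(\zeta)$ lie in $\{\re\lambda\le-\theta_0\min\{\zeta^2,1\}\}$. The generalized eigenfunctions of $L(0)$ for eigenvalues on the imaginary axis lie in the span of $\partial_{x_1}U,\partial_{x_2}U,\partial_\varphi U$.
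\end{enumerate}
The coefficients in \eqref{eq:disp} are real, and $d_\parallel,d_\perp>0$ by (S1). For small $\zeta$, condition (S3) expresses that the tension of the filament and the diffusivity of its twist are positive. If $D$ is a multiple of the identity, then it is enough to check (S1) for $\xi_2=\xi_3=0$ and (S3) for $\zeta=0$.

Let $\psi_\infty$ span the kernel of $A(0)^*$, normalized so that $\psi_\infty\cdot u_\infty'$ has mean $1$. Fix a cutoff function $\chi(r)$ which vanishes for $r\le1$ and equals $1$ for $r\ge2$. We set
\[ \psi=\chi\,\psi_\infty(\Theta),\qquad \phi=-\omega^{-1}\partial_tu_*(\cdot,0)=u_\infty'(\Theta)+O(r^{-1}). \]

\subsection{Parabolic equations}\label{ss:par}
If $V$ is a bounded matrix function, then the solutions of $v_t=D\Delta v+Vv$ of at most exponential growth satisfy
\begin{equation}\label{eq:gauss}
|v(t)|\le Ce^{C(t-s)}e^{d_{\max}(t-s)\Delta}|v(s)| ,
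\end{equation}
where $d_{\max}$ is the largest entry of $D$. Indeed, the kernel of $e^{tD\Delta}$ is bounded by a multiple of that of $e^{d_{\max}t\Delta}$, and one iterates Duhamel's formula. We denote by $E(t,s)$ the solution operator for $V=f'(u_*)$.

Let $C_b^\infty$ be the class of functions which are bounded with all derivatives. We will use the following classical facts \cite[Ch.~V]{LSU}, \cite[Ch.~1--3]{Fri} on uniformly parabolic \emph{scalar} equations
\[ \gamma_t=a^{ij}\partial_{ij}\gamma+b^i\partial_i\gamma+b^0\gamma+J^{ij}\partial_i\gamma\,\partial_j\gamma \]
with coefficients in $C_b^\infty$ and $b^0\le0$. Data in $C_b^\infty$ have a unique global solution, which stays in $C_b^\infty$, and the comparison principle holds. If $|\gamma|\le1$ on a unit parabolic cylinder, then on any smaller cylinder all derivatives of $\gamma$ are bounded in terms of the coefficients. If $J=0$, then the fundamental solution and its derivatives obey Gaussian bounds on bounded time intervals. By compactness and uniqueness, the fundamental solutions therefore converge in $L^1$ at each positive time, if the coefficients converge locally with uniform bounds.

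\subsection{A result from Fourier analysis}
\begin{Lemma}\label{Lem:mult}
Let $F$ be a smooth function on $\IR^\nu$ with values in a Banach space. If $\|\partial^\alpha F(\xi)\|\le\mu t^{|\alpha|/2}e^{-\theta t|\xi|^2}$ for $|\alpha|\le\nu+1$, then
\[ \Big\|\int e^{i\xi\cdot y}F(\xi)\,d\xi\Big\|\le C(\nu,\theta)\,\mu\, t^{-\nu/2}\big(1+|y|/\sqrt t\big)^{-\nu-1}. \]
The integral of the right hand side over $y$ is at most $C\mu$.
\end{Lemma}
\begin{proof}
Rescale to $t=1$ and integrate by parts $\nu+1$ times.
\end{proof}

\subsection{The linearization at the wave train}
Let $E^\infty(t,s)$ be the solution operator for $V=f'(u_\infty(kX_1-\omega t))$, and put
\[ \cH^\infty=d_\perp\Delta+(d_\parallel-d_\perp)\partial_1^2-c\partial_1 . \]
From now on $\tau$ always denotes an integer multiple of $T$ with $\tau\ge2$. The next lemma is of a familiar type, compare \cite{dR}.

\begin{Lemma}\label{Lem:plane}
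There are $\eta_1\in(0,1]$ and $C$ such that for $0\le\eta\le\eta_1$ and $t\ge s$
\begin{gather*}
\|e^{-\eta X_1}E^\infty(t,s)v\|_\infty\le Ce^{-c\eta(t-s)/2}\|e^{-\eta X_1}v\|_\infty,\\
\big\|E^\infty(\tau,0)v-u_\infty'(kX_1)\,e^{\tau\cH^\infty}\big(\psi_\infty(kX_1)\cdot v\big)\big\|_\infty\le C\tau^{-1/2}\|v\|_\infty .
\end{gather*}
\end{Lemma}
\begin{proof}
In the coordinate $Y=X-(\omega/k)te_1$ the equation reads $v_t=\cA v$, where $\cA$ is independent of $t$ and periodic for the lattice $\mathbb L=(2\pi/k)\IZ^3$. By this and \eqref{eq:gauss} we may assume $s=0$ and $t\ge1$. Let $G_t$ be the kernel of $e^{t\cA}$. Let $G_t^\xi$ be the kernel of $e^{t\cA(\xi)}$ on $\IR^3/\mathbb L$, where $\cA(\xi)=e^{-i\xi\cdot Y}\cA e^{i\xi\cdot Y}$. The function
\[ e^{i\xi\cdot(Y-Y')}G^\xi_t(Y,Y')=\sum_{j\in\mathbb L}e^{-i\xi\cdot j}G_t(Y+j,Y') \]
is entire and $k\IZ^3$-periodic in $\xi$. So $G_t(Y,Y')$ is its mean value over the points $\xi^\eta=\xi-i\eta e_1$ with $\xi\in[-|k|/2,|k|/2]^3$.

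The operator $\cA(\xi)$ is the direct sum of the operators $A(\xi+\xi')+i\omega\xi_1/k$ over $\xi'\in\{0\}\times k\IZ^2$. By (S1), for $\xi$ in the cube its spectrum lies in the open left half plane, except for one simple eigenvalue at $\xi=0$. For small complex $\xi$ let $\Pi^\xi$ be the kernel of the corresponding spectral projection. Thus
\[ \Pi^0(Y,Y')=(|k|/2\pi)^3\,u_\infty'(kY_1)\otimes\psi_\infty(kY_1'). \]
Take a cutoff function $\chi_0(\xi)$ with small support which equals $1$ near $0$, and then take $\eta_1$ small. By analytic perturbation theory and parabolic smoothing,
\[ G_t^{\xi^\eta}-\chi_0(\xi)\exp\big(t\lambda(\xi^\eta)+it\omega\xi^\eta_1/k\big)\Pi^{\xi^\eta}=O(e^{-2\theta t}) \]
for some $\theta>0$, uniformly in $Y,Y'$ and with four derivatives in $\xi$. We integrate this remainder by parts, which by periodicity produces no boundary terms. If $\eta_1|\omega/k|\le\theta$, we obtain, with $X'=Y'$,
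\begin{multline*}
e^{-\eta(X_1-X_1')}G_t(Y,Y')=|k|^{-3}\int\chi_0(\xi)e^{i\xi\cdot(X-X')+t\lambda(\xi^\eta)}\Pi^{\xi^\eta}(Y,Y')\,d\xi\\
+O\big(e^{-\theta t}(1+|Y-Y'|)^{-4}\big).
\end{multline*}
The operator $A(-i\eta e_1)$ is real and $\lambda$ is even in $\xi_2,\xi_3$. Hence for small $\eta$
\[ \lambda(\xi^\eta)=\lambda(-i\eta e_1)-ic_\eta\xi_1+\lambda_\eta(\xi), \]
where $c_\eta$ is real, $\lambda(-i\eta e_1)\le-c\eta/2$, $\lambda_\eta=O(|\xi|^2)$ and $\re\lambda_\eta\le-\frac12\theta_0|\xi|^2$ on the support of $\chi_0$.

Now apply Lemma \ref{Lem:mult} with $y=X-X'-c_\eta te_1$. The choice $F=\chi_0e^{t\lambda_\eta}\Pi^{\xi^\eta}$, $\mu=C$ gives the first estimate. The second follows from the choice $\eta=0$,
\[ F=\chi_0e^{t\lambda_0}\Pi^\xi-e^{-t(d_\parallel\xi_1^2+d_\perp(\xi_2^2+\xi_3^2))}\Pi^0,\qquad\mu=Ct^{-1/2}.\qedhere \]
\end{proof}

\subsection{The linearization in the far field}
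Let $e=\nabla\br$, and abbreviate $\gamma_e=e\cdot\nabla\gamma$ and $\gamma_{ee}=\nabla^2\gamma(e,e)$. The operator
\[ \cH\gamma=d_\perp\Delta\gamma+(d_\parallel-d_\perp)\gamma_{ee}-c\gamma_e-\br^{-2}\gamma \]
is uniformly elliptic because $|e|\le1$. Its last term is added to damp the region near the axis. We write $P_t=e^{t\cH}$ and note that for functions $F(\br)$
\begin{equation}\label{eq:radial}
|\cH F+cF'+\br^{-2}F|\le C\big(|F'|/\br+|F''|\big).
\end{equation}
For integers $n\ge0$ put
\[ t_n=n\tau,\qquad \ell_n=1+\min\{n,\br/\tau\}. \]

\begin{Lemma}\label{Lem:farlin}
There is a constant $C$, and for each $\tau$ a radius $R$, such that the following holds on $\{r\ge R\}$ for $0\le s\le t\le\tau$.
\begin{enumerate}[(a)]
\item $|E(t,s)v|\le Ce^{\eta r-c\eta(t-s)/2}\|v\|_\eta$ for $0\le\eta\le\eta_1$.
\item If $|v|\le\ell_n^{-3/2}$ on $\IR^3$ for some $n$, then
\[ |E(t,s)v|\le C\ell_n^{-3/2},\qquad |E(\tau,0)v-\phi P_\tau(\psi\cdot v)|\le C\tau^{-1/2}\ell_n^{-3/2}. \]
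\end{enumerate}
\end{Lemma}
\begin{proof}
Let $W$ be $e^{\eta r}$ or $\ell_n^{-3/2}$, and let $|v|\le W$. In both cases
\begin{equation}\label{eq:slow}
W(X)\le e^{|X-X_0|}W(X_0)\qquad\text{for all }X,X_0 .
\end{equation}
Fix $X_0$ and rotate the coordinates so that $x_0=(r_0,0)$. We write $o(1)$ for quantities which, for fixed $\tau$, tend to $0$ as $r_0\to\infty$, uniformly in all other data. On the ball of radius $r_0^{1/4}$ around $X_0$ we have
\[ \Theta=\Theta(x_0)+k(X_1-r_0)+o(1),\quad r=X_1+o(1),\quad \ell_n=(1+o(1))\ell_n(X_0), \]
and the coefficients of $\cH-\cH^\infty$ are $o(1)$ with all derivatives.

Each of the following replacements changes the quantities in the lemma at $X_0$ by $o(1)W(X_0)$. First, we set $v=0$ outside the ball. This is allowed by \eqref{eq:slow} and the Gaussian bounds. Second, we replace $E$ by the solution operator for the plane wave $u_\infty(\Theta(x_0)+k(X_1-r_0)-\omega t)$. This is allowed by Duhamel's formula and \eqref{eq:gauss}, since the two potentials are bounded and differ by $o(1)$ on the ball. Third, we replace $\phi$ and $\psi$ by their plane wave versions, and $P_\tau$ by $e^{\tau\cH^\infty}$. After a translation in $X_1$, the claims now follow from Lemma \ref{Lem:plane}.
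\end{proof}

\section{Outline of the proof}\label{sec:outline}

In \cite{Bam} the manifold is divided into a compact part and cusps. On a cusp, the deformations of the cross-section form a neutral mode which diffuses and drifts outward, and all other modes are damped. In a suitable gauge the neutral mode interacts with itself only through terms quadratic in its derivative. These terms are critical, and they are controlled by the scale invariant norms of Koch and Lamm \cite{KL}. The result is a bound on the cusp in terms of the data on its parabolic boundary. A weighted estimate, which does not see the far end of the cusp, supplies these data, and a continuity argument closes the loop.

The far field of a scroll wave has the same structure. The radius $r$ takes the place of the coordinate along the cusp, the phase of the wave train is the neutral mode, and the drift is $c$. Accordingly we prove two estimates for solutions which are uniformly close to $u_*$. Theorem \ref{Thm:far} bounds $\|u-u_*\|_\infty$ by its initial value and by $\sup_t\|u-u_*\|_\eta$. As in Bamler's estimate for the invariant flow on a cusp, the boundary data need not decay in time. This is essential here, since the filament need not come to rest. Theorem \ref{Thm:fil} bounds $\|u-u_*\|_\eta$ by its initial value. Unlike the compact part in \cite{Bam}, the filament is itself critical, and this is where we use the Koch--Lamm norms. We use the bound $\|v^2\|_\eta\le\|v\|_\infty\|v\|_\eta$ in the manner of Pego and Weinstein \cite{PW}.

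In both theorems we parametrize the neutral mode by an exact symmetry, so that it enters the error only through its derivatives. We then add correctors, as in the theory of modulated wave trains \cite{DSSS} and in \cite{Kee}. This turns each solution of a model equation into an approximate solution of \eqref{eq:RD}, with an error of third order in the derivatives.

We have no pointwise bounds on the Green's function of $u_*$. Instead we iterate over time intervals of a large fixed length $\tau$, somewhat as in the renormalization method \cite{BK}. At each time $t_n$ we project the remainder onto the neutral mode and add the result to the data of the model equation. At time $t_{n+1}$ this has removed all but a fraction $\tau^{-1/2}$ of the remainder. Three derivatives of the correction gain a factor $\tau^{-3/2}$, so the new error which it causes during one interval is also smaller by a factor $\tau^{-1/2}$. The corrections are therefore summable.

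We fix $\eta\in(0,\min\{\eta_0,\eta_1,\eta_2\}]$, with $\eta_2$ from Lemma \ref{Lem:HJ}. Until $\tau$ has been chosen, $C$ and $\theta>0$ denote constants which depend only on $D,f,u_*$ and $\eta$, whereas $C_\tau$ may also depend on $\tau$. Sections \ref{sec:far} and \ref{sec:fil} use independent values of $\tau$. In both, $u$ is a solution of \eqref{eq:RD} on $[0,t_*)$, $t_*\le\infty$, with $u(0)\in C_b^\infty$.

\section{The flow in the far field}\label{sec:far}

\subsection{Introduction}
The goal of this section is the following theorem. It does not use (S3).

\begin{Theorem}\label{Thm:far}
There are $\delta_{far}>0$ and $C_{far}<\infty$ such that the following holds. Assume that $\|u(t)-u_*(t)\|_\infty\le\delta_{far}$ for $t<t_*$, and set
\[ H=\max\Big\{\|u(0)-u_*(0)\|_\infty,\ \sup_{t<t_*}\|u(t)-u_*(t)\|_\eta\Big\}. \]
Then $\|u(t)-u_*(t)\|_\infty\le C_{far}H$ for $t<t_*$.

If in addition $t_*=\infty$, the function $u(0)-u_*(0)$ decays along the axis and $\|u(t)-u_*(t)\|_\eta\to0$, then $\|u(t)-u_*(t)\|_\infty\to0$.
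\end{Theorem}

\subsection{Calculations}
By (S1), for every smooth periodic function $g_j$ there are a number $a_j$ and a smooth periodic function $q_j$ with $A(0)q_j=a_ju_\infty'-g_j$. We apply this successively to
\begin{gather*}
g_1=2kDu_\infty'',\qquad g_2=2kDq_1'-a_1q_1,\qquad g_3=Du_\infty',\\
g_4=2kDq_1''-a_1q_1'+\tfrac12f''(u_\infty)(q_1,q_1),\qquad g_5=Du_\infty''.
\end{gather*}
Since $A(\xi)=A(0)+2ik\xi_1D\partial_\vartheta-|\xi|^2D$, the function $q^\xi=u_\infty'+i\xi_1q_1-\xi_1^2q_2-|\xi|^2q_3$ satisfies
\[ A(\xi)q^\xi=(ia_1\xi_1-a_2\xi_1^2-a_3|\xi|^2)q^\xi+O(|\xi|^3). \]
Comparison with \eqref{eq:disp} gives $a_1=-c$, $a_2=d_\parallel-d_\perp$ and $a_3=d_\perp$. Also $a_5=a_1/2k\ne0$.

For a scalar function $\gamma(X,t)$ put
\[ (I_1,\dots,I_5)=(\gamma_e,\ \gamma_{ee},\ \Delta\gamma,\ \gamma_e^2,\ |\nabla\gamma|^2). \]
Our model is the \emph{phase equation}
\begin{equation}\label{eq:HJ}
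\gamma_t=\cH\gamma+a_4\gamma_e^2+a_5|\nabla\gamma|^2=\sum_ja_jI_j-\br^{-2}\gamma ,
\end{equation}
and the associated approximate solution is
\[ \cV[\gamma]=u_*(x,t-\gamma/\omega)+\chi\sum_jq_j(\vartheta)I_j,\qquad\vartheta=\Theta-\omega t+\gamma . \]
Write $\cN(u)=u_t-D\Delta u-f(u)$.

\begin{Lemma}\label{Lem:res}
Let $\gamma$ solve \eqref{eq:HJ}, and let $h\le1$. At any point where $|\nabla^j\gamma|\le h$ for $0\le j\le4$, we have $|\cN(\cV[\gamma])|\le Ch$. If moreover $r>2$, $1\le\rho\le3r$ and
\[ |\nabla^j\gamma|\le h\rho^{-\min\{j,3\}/2}\qquad(0\le j\le4) \]
at this point, then $|\cN(\cV[\gamma])|\le Ch\rho^{-3/2}$.
\end{Lemma}
\begin{proof}
Eliminate time derivatives of $\gamma$ by \eqref{eq:HJ}. The first claim then follows from $\cN(\cV[0])=0$.

For the second, let $\equiv$ denote equality up to $O(h\rho^{-3/2})$. This absorbs $r^{-2}\gamma$, every derivative of $\gamma$ with a factor $r^{-1}$, and every monomial with at least three derivatives in total. In particular $\partial_tI_1\equiv-cI_2$, $e\cdot\nabla I_1\equiv I_2$ and $\Delta I_1\equiv0$, while $\partial_tI_j$, $\nabla I_j$ and $\Delta I_j$ are $\equiv0$ for $j\ge2$.

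Let $\tilde u=u_*(x,t-\gamma/\omega)$. Since $u_*$ is an exact solution, every term of $\cN(\tilde u)$ contains a derivative of $\gamma$. So we may insert \eqref{eq:asym}, and with all periodic functions evaluated at $\vartheta$ we get
\[ \cN(\tilde u)\equiv u_\infty'\sum_ja_jI_j-g_1I_1-g_3I_3-g_5I_5 . \]
Next, $\vartheta_t=-\omega+\gamma_t$, $\nabla\vartheta=ke+\nabla\gamma+O(r^{-1})$ and $\Delta\vartheta=\Delta\gamma+O(r^{-1})$. So for $\mathcal L=\partial_t-D\Delta-f'(\tilde u)$
\begin{align*}
\mathcal L(q_1I_1)&\equiv-(A(0)q_1)I_1-(cq_1+2kDq_1')I_2-(cq_1'+2kDq_1'')I_4,\\
\mathcal L(q_jI_j)&\equiv-(A(0)q_j)I_j\qquad(j\ge2).
\end{align*}
The Taylor remainder of $f$ at $\tilde u$ contributes $-\frac12f''(u_\infty)(q_1,q_1)I_4$. Altogether
\[ \cN(\cV[\gamma])\equiv\sum_j\big(a_ju_\infty'-g_j-A(0)q_j\big)I_j=0.\qedhere \]
\end{proof}

\subsection{The phase equation}
Denote the solution of \eqref{eq:HJ} with data $g\in C_b^\infty$ by $\Sigma(t)g$. By comparison with constants, $\|\Sigma(t)g\|_\infty\le\|g\|_\infty$.

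\begin{Lemma}\label{Lem:HJ}
There are $h_0,\theta_1,\eta_2\in(0,1]$ with the following property. Let $\gamma,\tilde\gamma$ be solutions of \eqref{eq:HJ} with $|\gamma|,|\tilde\gamma|\le h\le h_0$, let $d=\tilde\gamma-\gamma$, and let $0\le j\le4$.
\begin{enumerate}[(a)]
\item If $1\le t\le\theta_1r_0$ and $|d(0)|\le\mu$ on $\{r\ge r_0/2\}$, then on $\{r=r_0\}$
\[ t^{j/2}|\nabla^jd(t)|+h^{-1}|d(t)-P_td(0)|\le C(\mu+he^{-r_0/16}). \]
\item $\|\nabla^j\gamma(t)\|_{\eta'}\le Ce^{-c\eta't/2}\|\gamma(0)\|_{\eta'}$ for $t\ge1$ and $0\le\eta'\le\eta_2$.
\end{enumerate}
\end{Lemma}
\begin{proof}
We first claim that
\begin{equation}\label{eq:square}
|d(t)|+h^{-1}|d(t)-P_td(0)|\le C\big(P_t(d(0)^2)\big)^{1/2}.
\end{equation}
Put $\square=\partial_t-\cH$, $d_0=\min\{d_\parallel,d_\perp\}$, $G=\gamma^2+\tilde\gamma^2$ and $\mathcal E^2=|\nabla\gamma|^2+|\nabla\tilde\gamma|^2$. For small $h_0$ we have
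\[ \square G\le-d_0\mathcal E^2,\qquad|\square d|\le C\mathcal E|\nabla d|,\qquad\square d^2\le-d_0|\nabla d|^2+C_1\mathcal E^2d^2 . \]
Let $C_2=(2C_1+1)/d_0$. If $h_0$ is small, then $C_2G\le1$, and the product rule gives
\[ \square\big(d^2(1+C_2G)\big)\le-d_0|\nabla d|^2-\mathcal E^2d^2+Ch\,\mathcal E|d||\nabla d|\le-\tfrac12d_0|\nabla d|^2 . \]
By Duhamel's formula,
\[ d(t)^2+\frac{d_0}2\int_0^tP_{t-s}|\nabla d|^2\,ds\le2P_t(d(0)^2),\qquad d_0\int_0^tP_{t-s}\mathcal E^2\,ds\le2h^2 . \]
Since $|d(t)-P_td(0)|\le C\int_0^tP_{t-s}(\mathcal E|\nabla d|)\,ds$, the Cauchy--Schwarz inequality yields \eqref{eq:square}.

Next let $X_0$ be a point of radius $r_0$ and let $1\le\sigma\le t$. Assume that $\sigma=1$ or $(c+1)\sigma\le r_0/4$. We claim that
\begin{equation}\label{eq:interior}
|\nabla^jd|(X_0,t)\le C\sigma^{-j/2}\sup\big\{|d|(X,s):|X-X_0|\le(c+1)\sigma,\ t-\sigma\le s\le t\big\}.
\end{equation}
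To see this, substitute $X=X_0+c\sigma s'e(X_0)+\sqrt\sigma X'$ and $s=t+\sigma s'$, where $|X'|\le1$ and $-1\le s'\le0$. The second order and the quadratic terms of \eqref{eq:HJ} keep their form. The drift becomes $-c\sqrt\sigma(e(X)-e(X_0))$ and the zero order coefficient becomes $-\sigma\br^{-2}$. The center of the cylinder moves radially, and $e$ agrees up to $O(r^{-2})$ with a field which is homogeneous of degree $0$. Hence $e(X)-e(X_0)=O(\sqrt\sigma/(1+r_0))$, with all derivatives in $X'$ and $s'$. So the new coefficients are uniformly bounded with all derivatives. By subsection \ref{ss:par} the same is true for $\gamma$ and $\tilde\gamma$ on a smaller cylinder. There $d$ solves a homogeneous linear equation with controlled coefficients, and \eqref{eq:interior} is the Schauder estimate.

By \eqref{eq:radial} we have $P_se^{-\br}\le e^{Cs-\br}$. In the setting of (a), $d(0)^2\le\mu^2+4h^2e^{1+r_0/2-\br}$. So for small $\theta_1$
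\[ P_s(d(0)^2)\le\mu^2+Ch^2e^{-r_0/8}\qquad\text{for } r\ge\tfrac34r_0,\ s\le\theta_1r_0 . \]
Now (a) follows from \eqref{eq:square} and \eqref{eq:interior} with $\sigma=t$.

For $F=e^{2\eta'\br}$ and small $\eta'$, \eqref{eq:radial} gives
\[ \cH F\le\big(-2c\eta'-\br^{-2}+C\eta'/\br+C\eta'^2\big)F\le-c\eta'F . \]
Thus $P_tF\le e^{-c\eta't}F$, and (b) follows from \eqref{eq:square} and \eqref{eq:interior} with $\tilde\gamma=0$ and $\sigma=1$.
\end{proof}

The next lemma shows that repeated corrections near the axis do not pile up, because the drift carries them away.

\begin{Lemma}\label{Lem:barrier}
Let $\tau$ be sufficiently large and $0<\mu\le1$. Assume that for $n_0\le i<n$
\[ \gamma^{i+1}(t)=\Sigma(t-t_i)\big(\gamma^i(t_i)+g^i\big),\qquad|g^i|\le\kappa_i+\mu(1+\br/\tau)^{-5/4} \]
with constants $\kappa_i\ge0$. Let $\Gamma(z,t)\ge0$ be a solution in $C_b^\infty$ of
\begin{equation}\label{eq:Gamma}
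\Gamma_t=d_\perp\Gamma_{zz}+|a_5|\Gamma_z^2
\end{equation}
with $|\gamma^{n_0}(t_{n_0})|\le\Gamma(t_{n_0})$. Then
$|\gamma^n(t_n)|\le C\mu+\sum_{i=n_0}^{n-1}\kappa_i+\Gamma(t_n)$.
\end{Lemma}
\begin{proof}
Put $y=1+\br/\tau$ and $\Lambda=10+16/c$. For $0\le t\le\tau$ let
\[ W=\mu\Lambda(2-y^{-1/4})+\mu(1-t/\tau)y^{-5/4}. \]
Its derivative $W'$ with respect to $\br$ lies between $\frac18$ and $\frac14$ times $\mu\Lambda\tau^{-1}y^{-5/4}$. Therefore
\[ W_t\ge-\tfrac c2W',\qquad W\ge4\tau W',\qquad|W''|+W'^2\le CW'/\tau . \]
By \eqref{eq:radial}, if $\tau$ is large,
\[ W_t-\cH W-|a_4|W_e^2-|a_5||\nabla W|^2\ge W'\Big(\frac c2-\frac C{\br}-\frac C\tau+\frac{4\tau}{\br^2}\Big)\ge0 . \]
The vector $\nabla\Gamma$ is orthogonal to $e$ and to $\nabla W$. So for any constant $\kappa\ge0$ the function $W(t-t_i)+\kappa+\Gamma(t)$ is a supersolution of \eqref{eq:HJ} on $[t_i,t_{i+1}]$, and its negative is a subsolution. Since $W(0)=W(\tau)+\mu y^{-5/4}$, induction gives $|\gamma^n(t_n)|\le W(\tau)+\sum\kappa_i+\Gamma(t_n)$.
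\end{proof}

\subsection{Final argument}
\begin{proof}[Proof of Theorem \ref{Thm:far}]
Start with $\gamma^0=0$. As long as $t_n<t_*$, define
\[ v^n=u-\cV[\gamma^n],\qquad v_n=v^n(t_n),\qquad\gamma^{n+1}(t)=\Sigma(t-t_n)\big(\gamma^n(t_n)+\psi\cdot v_n\big). \]
We will choose first $\tau$, then radii $R_1\le R$, then $K\ge1$, and finally $\delta_{far}$. Put $h=KH$, which we may assume to be positive. As $H\le\delta_{far}$, we can make $h$ as small as we like in terms of $\tau$. We prove by induction that
\begin{equation}\label{eq:ind}
|v_n|\le h\ell_n^{-3/2}.
\end{equation}
The quantity $\tau\ell_n$ is comparable to the time since the characteristic through the given point left the axis or the initial slice. It plays the role of the square of the local scale in \cite{Bam}. For $n=0$, \eqref{eq:ind} is clear. Assume that it holds up to $n$.

\emph{Step 1: the size of the phase.} We apply Lemma \ref{Lem:barrier} with $n_0=0$, $\Gamma=0$, $\mu=Ch$ and $\kappa_i=Ch(1+i)^{-3/2}$. It shows that $|\gamma^i|\le Ch$ on the whole domain of $\gamma^i$, for $i\le n+1$. So Lemma \ref{Lem:HJ} applies to these solutions. Its part (b) gives $\|\gamma^i(t)\|_{C^4}\le Ch$ for $t\ge t_i$.

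\emph{Step 2: the derivatives of the phase.} We claim that there is an $R_1=R_1(\tau)$ such that
\begin{equation}\label{eq:dergamma}
|\nabla^j\gamma^n|\le Ch(\tau\ell_n)^{-\min\{j,3\}/2}\quad\text{on }\{r\ge R_1\}\times[t_n,t_{n+1}],\quad 1\le j\le4 .
\end{equation}
We may assume $n\ge1$. Fix a point of radius $r_0$, let $\ell$ be the value of $\ell_n$ there, and put $l=\lceil\theta_1\ell/2\rceil$. Then $1\le l\le n$ and $l\le(n+2)/2$. Also $(l+1)\tau\le\theta_1r_0$ if $r_0\ge R_1$. Write
\[ \gamma^n=\gamma^{n-l+1}+\sum_{i=n-l+1}^{n-1}(\gamma^{i+1}-\gamma^i). \]
The first term has solved \eqref{eq:HJ} since time $t_{n-l}$. Comparing it with $0$ in Lemma \ref{Lem:HJ}(a), we bound its $j$-th derivative by $Ch(\tau\ell)^{-j/2}$. In the sum we have $\ell_i\ge\ell/2$ on $\{r\ge r_0/2\}$, so $|\psi\cdot v_i|\le Ch\ell^{-3/2}$ there. Moreover $e^{-r_0/16}\le C\ell^{-3/2}$. By Lemma \ref{Lem:HJ}(a), the $j$-th derivative of the sum is at most
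\[ Ch\ell^{-3/2}\tau^{-j/2}\sum_{1\le\nu<l}\nu^{-j/2}\le Ch(\tau\ell)^{-\min\{j,3\}/2}. \]
This proves \eqref{eq:dergamma}.

\emph{Step 3: the remainder on one interval.} On $[t_n,t_{n+1}]\cap[0,t_*)$ we have
\[ (\partial_t-D\Delta-f'(u_*))v^n=Vv^n-\cN(\cV[\gamma^n]),\qquad|V|\le C(\delta_{far}+h). \]
Lemma \ref{Lem:res} with $\rho=\tau\ell_n$ and Steps 1 and 2 give
\[ |\cN(\cV[\gamma^n])|\le Ch(\tau\ell_n)^{-3/2}+Ch\mathbf 1_{\{r\le R_1\}} . \]
The right hand side is at most $C_\tau h\ell_n^{-3/2}$. So by \eqref{eq:gauss} and \eqref{eq:slow}
\begin{equation}\label{eq:block}
|v^n|\le C_\tau h\ell_n^{-3/2}
\end{equation}
on this interval. Hence $|Vv^n|\le h(\tau\ell_n)^{-3/2}$ if $\delta_{far}$ and $h$ are small.

Suppose from now on that $t_{n+1}<t_*$. We insert these bounds into Duhamel's formula. By \eqref{eq:gauss}, the part of the forcing which is supported in $\{r\le R_1\}$ contributes at most $C_\tau he^{-r}$. To the rest and to $v_n$ we apply Lemma \ref{Lem:farlin}(b). If $R=R(\tau)$ is large, we obtain
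\begin{equation}\label{eq:step}
|v^n(t_{n+1})-\phi P_\tau(\psi\cdot v_n)|\le C\tau^{-1/2}h\ell_n^{-3/2}\qquad\text{on }\{r\ge R\}.
\end{equation}

\emph{Step 4: the correction.} Let $d=(\gamma^{n+1}-\gamma^n)(t_{n+1})$. On $\{r\ge R\}$, Lemma \ref{Lem:HJ}(a) gives
\[ \tau^{j/2}|\nabla^jd|+h^{-1}|d-P_\tau(\psi\cdot v_n)|\le Ch\ell_n^{-3/2}. \]
By Step 1 and the definition of $\phi$, at time $t_{n+1}$
\[ |\cV[\gamma^{n+1}]-\cV[\gamma^n]-\phi d|\le C\big(h|d|+|\nabla d|+|\nabla^2d|\big). \]
If $h\le\tau^{-1/2}$, then these estimates and \eqref{eq:step} yield $|v_{n+1}|\le C\tau^{-1/2}h\ell_n^{-3/2}$ on $\{r\ge R\}$. Since $\ell_{n+1}\le2\ell_n$, this proves \eqref{eq:ind} for $n+1$ on $\{r\ge R\}$, provided that $\tau$ is large.

\emph{Step 5: the region near the axis.} Put
\[ b_i=\sum_{j\le2}\|\nabla^j\gamma^i(t_i)\|_\eta,\qquad H_i=\|u(t_i)-u_*(t_i)\|_\eta\le H . \]
By the definition of $\cV$ and Lemma \ref{Lem:HJ}(b), for large $\tau$,
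\begin{equation}\label{eq:b}
\|v_i\|_\eta\le H_i+Cb_i,\qquad b_{i+1}\le Ce^{-c\eta\tau/2}(b_i+H_i)\le\tfrac12(b_i+H_i).
\end{equation}
So $b_{n+1}\le H$, and $|v_{n+1}|\le Ce^{\eta R}H$ on $\{r\le R\}$. The constant does not depend on $K$. The choice $K=Ce^{\eta R}(2+R)^{3/2}$ therefore completes the induction.

Now \eqref{eq:block} and Step 1 show that $\|u-u_*\|_\infty\le C_\tau KH$, which is the first claim.

\emph{Step 6: convergence.} Let the additional hypotheses hold. If $\Gamma$ solves \eqref{eq:Gamma}, then $\exp(|a_5|\Gamma/d_\perp)-1$ solves a heat equation. So if $\Gamma$ decays along the axis initially, then it does so at all times and tends to $0$ uniformly as $t\to\infty$. By comparison, $\Sigma(t)$ preserves decay along the axis. By interpolation this property passes to the derivatives of a function in $C_b^\infty$, and by \eqref{eq:gauss} it holds for $u(t)-u_*(t)$. By induction, all $\gamma^n(t_n)$ and $v_n$ decay along the axis.

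Since $H_i\to0$, \eqref{eq:b} gives $\|v_i\|_\eta\to0$. Together with \eqref{eq:ind}, this shows that $\|v_i\|_\infty\to0$. It also shows that for any $\mu>0$ and all large $n_0$
\[ |\psi\cdot v_i|\le Ch(1+i)^{-3/2}+\mu(1+\br/\tau)^{-5/4}\qquad(i\ge n_0). \]
Lemma \ref{Lem:barrier}, with a $\Gamma$ which decays along the axis, gives
\[ \limsup_{n\to\infty}\|\gamma^n(t_n)\|_\infty\le C\mu+Chn_0^{-1/2}. \]
Thus $\gamma^n(t_n)\to0$ uniformly, and by Step 1 and interpolation also in $C^2$. It follows that $\|u(t_n)-u_*(t_n)\|_\infty\to0$, and \eqref{eq:gauss} covers the intermediate times.
\end{proof}

\section{The flow near the filament}\label{sec:fil}

\subsection{Introduction}
Write $y=(x,t)\in\IR^3$. For a function $p(z,t)\in\IR^3$ put $u_p=u_*(y+p(z,t))$. In this section we prove:

\begin{Theorem}\label{Thm:fil}
There are $\delta_{fil}>0$ and $C_{fil}<\infty$ such that the following holds. Assume that $\|u(t)-u_*(t)\|_\infty\le\delta_{fil}$ for $t<t_*$, and set $\eps=\|u(0)-u_*(0)\|_\eta$. Then
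\[ \|u(t)-u_*(t)\|_\eta\le C_{fil}\,\eps\qquad\text{for }t<t_* . \]
If $t_*=\infty$, then assertion (b) of Theorem \ref{Thm:main} holds. If moreover $u(0)-u_*(0)$ decays along the axis, then $\|u(t)-u_*(t)\|_\eta\to0$.
\end{Theorem}

\subsection{The linear flow}
Let $Y_\eta$ be the Banach space of continuous functions on $\IR^2$ with $\|v\|_\eta<\infty$. Define operators on $Y_\eta$ by
\[ E(t,s)(e^{i\zeta z}v)=e^{i\zeta z}E_\zeta(t,s)v,\qquad M(\zeta)=E_\zeta(T,0). \]
They belong to the potential $f'(u_*)-\zeta^2D$, so they extend to entire functions of $\zeta^2$. Let $\Phi(t)=\partial_yu_*(\cdot,t):\IR^3\to Y_\eta$. This map is injective and $T$-periodic, and $E_0(t,s)\Phi(s)=\Phi(t)$.

\begin{Lemma}\label{Lem:spec}
For real $\zeta$, the spectrum of $M(\zeta)$ outside the closed disc of radius $e^{-c\eta T/2}$ consists of isolated eigenvalues of finite multiplicity, whose modulus is at most $\exp(-T\theta_0\min\{\zeta^2,1\})$. The only eigenvalue of $M(0)$ on the unit circle is $1$, and its generalized eigenspace is the range of $\Phi(0)$. The same holds with $\eta/2$ in place of $\eta$.
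\end{Lemma}
\begin{proof}
Let $\tau=nT$. By parabolic smoothing, $M(\zeta)^n$ followed by a cutoff to a bounded region is compact. If the region is large, then the rest has norm at most $Ce^{-c\eta nT/2}$ by Lemma \ref{Lem:farlin}(a). So the essential spectral radius is at most $e^{-c\eta T/2}$.

Let $\mathcal W$ be the generalized eigenspace of an eigenvalue outside this disc. It is finite dimensional and consists of smooth functions. The operators
\[ (\mathcal T(t)v)(r,\varphi)=(E_\zeta(t,0)v)(r,\varphi+\Omega t) \]
form the solution semigroup of $v_t=L(\zeta)v$, and $\mathcal T(T)=M(\zeta)$. They commute with $M(\zeta)$ and hence preserve $\mathcal W$. Differentiating pointwise at $t=0$, we see that $L(\zeta)$ preserves $\mathcal W$ and that $M(\zeta)=\exp(TL(\zeta))$ on $\mathcal W$. Now apply (S3).
\end{proof}

Write the spectral projection of $M(0)$ for the eigenvalue $1$ as $\Phi(0)\pi$, where $\pi:Y_\eta\to\IR^3$. It is the limit of $M(0)^n$, so it restricts to the corresponding projection on $Y_{\eta/2}$. For $T$-periodic functions $g(x,t)$ let
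\[ \Av(g)=\frac1T\int_0^T\pi E_0(T,t)g(t)\,dt . \]
Then $\Av(\Phi)$ is the identity. We define
\begin{equation}\label{eq:BQ}
B=\Av(D\Phi),\qquad Q=\Av(D\,\partial_y^2u_*).
\end{equation}
Functions on $\IR^3$ will be viewed as bounded continuous functions of $z$ with values in $Y_\eta$, and $\pi$ is applied for each $z$.

\begin{Lemma}\label{Lem:corelin}
The eigenvalues of $B$ have positive real part. Moreover $\|E(t,s)v\|_\eta\le C\|v\|_\eta$ for all $t\ge s$, and
\[ \|E(\tau,0)v-\Phi(0)e^{\tau B\partial_z^2}\pi v\|_\eta\le C\tau^{-1/2}\|v\|_\eta . \]
\end{Lemma}
\begin{proof}
For small $\zeta$, the spectral projection of $M(\zeta)$ for the eigenvalues near $1$ factors as $\Phi_\zeta\pi_\zeta$. Here $\pi_\zeta\Phi_\zeta=1$, and $\Phi_\zeta=\Phi(0)+O(\zeta^2)$ and $\pi_\zeta=\pi+O(\zeta^2)$ are analytic. By Duhamel's formula
\[ M(\zeta)=M(0)-\zeta^2\int_0^TE_0(T,t)DE_0(t,0)\,dt+O(\zeta^4). \]
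Since $(M(0)-1)\Phi(0)=0$ and $\pi(M(0)-1)=0$, it follows that
\[ \pi_\zeta M(\zeta)\Phi_\zeta=1-T\zeta^2B+O(\zeta^4)=e^{-T\zeta^2B(\zeta)},\qquad B(\zeta)=B+O(\zeta^2). \]
By Lemma \ref{Lem:spec}, the eigenvalues of $B(\zeta)$ have real part at least $\theta_0$ for small real $\zeta\ne0$. So the same is true for $B$. From now on we use on $\IR^3$ the inner product $\langle p,p'\rangle=\int_0^\infty e^{-tB}p\cdot e^{-tB}p'\,dt$, for which
\begin{equation}\label{eq:coerc}
\langle Bp,p\rangle\ge\theta|p|^2 .
\end{equation}

Let $\tau=nT$ and $F(\zeta)=M(\zeta)^n-\Phi(0)e^{-\tau\zeta^2B}\pi$. We claim that
\[ \|F(\zeta)\|\le C\tau^{-1/2}e^{-\theta\tau(\re\zeta)^2}\qquad\text{for }|\operatorname{Im}\zeta|\le\theta\tau^{-1/2}. \]
For small $\zeta$ this follows from \eqref{eq:coerc} and
\[ M(\zeta)^n=\Phi_\zeta e^{-\tau\zeta^2B(\zeta)}\pi_\zeta+O(e^{-\theta\tau}). \]
On a compact subset of $\IR\setminus\{0\}$ the spectral radius of $M(\zeta)$ is less than $1$. So $M(\zeta)^n$ decays exponentially, uniformly on a complex neighborhood of this set. For large $\zeta$, the proof of \eqref{eq:gauss} gives $\|M(\zeta)^n\|\le C\exp((C-d_{\min}\re(\zeta^2))\tau)$, where $d_{\min}$ is the smallest entry of $D$. This proves the claim.

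By Cauchy's estimates, Lemma \ref{Lem:mult} applies to $F$ with $t=\tau$ and $\mu=C\tau^{-1/2}$. The operator $E(\tau,0)-\Phi(0)e^{\tau B\partial_z^2}\pi$ is convolution in $z$ with the inverse Fourier transform of $F$, so the last estimate of the lemma follows. The kernel of $e^{tB\partial_z^2}$ is $t^{-1/2}G(z/\sqrt t)$ for a Schwartz function $G$. Hence the operators $E(nT,0)$ are uniformly bounded. By periodicity and \eqref{eq:gauss}, so are all $E(t,s)$.
\end{proof}

\subsection{Calculations}
If $g\in C_b^\infty$ is $T$-periodic, then the equation
\[ (\partial_t-D\Delta_x-f'(u_*))\Psi=g-\Phi\Av(g) \]
has a $T$-periodic solution in $Y_{\eta/2}$. Indeed, we need
\[ (1-M(0))\Psi(0)=\int_0^TE_0(T,t)\big(g-\Phi\Av(g)\big)dt . \]
The right hand side lies in $\ker\pi$, where $1-M(0)$ is invertible. By interior estimates all derivatives of $\Psi$ are $O(e^{\eta r/2})$.

Let $\Psi_1$ and $\Psi_2$ be such solutions for $g=D\Phi$ and $g=D\,\partial_y^2u_*$. For a solution $p$ of \eqref{eq:fil} with $|p|\le1$ we put
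\[ Z=\Psi_1(y+p)p_{zz}+\Psi_2(y+p)(p_z,p_z),\qquad\cU[p]=u_p+Z . \]
With all coefficients evaluated at $y+p$, the chain rule gives
\begin{align*}
(\partial_t-D\Delta)u_p&=f(u_p)+\Phi p_t-D\Phi p_{zz}-D\,\partial_y^2u_*(p_z,p_z),\\
(\partial_t-D\Delta)Z&=f'(u_p)Z+(D\Phi-\Phi B)p_{zz}+(D\,\partial_y^2u_*-\Phi Q)(p_z,p_z)+\mathcal R .
\end{align*}
Here $\mathcal R$ collects the terms in which $\partial_t$ or $\partial_z^2$ acts through $p$. After eliminating $p_t$, it is a sum of monomials in the $z$-derivatives of $p$. Each contains four derivatives in total and has a coefficient of size $O(e^{\eta r/2})$. We add the two identities and use \eqref{eq:fil}. For $w=u-\cU[p]$ this yields
\begin{multline*}
(\partial_t-D\Delta-f'(u_*))w=\big(f'(u_p)-f'(u_*)\big)w\\
+f(u)-f(u_p)-f'(u_p)(u-u_p)-\mathcal R .
\end{multline*}
From $u-u_p=w+Z$ we get $|u-u_p|^2\le2|u-u_p||w|+|Z|^2$. So if $|u-u_*|\le1$, then
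\begin{equation}\label{eq:w}
|(\partial_t-D\Delta-f'(u_*))w|\le C\big(|p|+|u-u_*|\big)|w|+C|Z|^2+|\mathcal R| .
\end{equation}
Note that $f$ is never evaluated at $\cU[p]$, which may be unbounded.

\subsection{The filament equation}
The following argument is that of Koch and Lamm \cite{KL}, which goes back to Koch and Tataru \cite{KT}. We include it because $B$ is a matrix.

\begin{Lemma}\label{Lem:KL}
There is an $\eps_1>0$ such that for continuous data $g$ with $\|g\|_\infty\le\eps_1$, equation \eqref{eq:fil} has a global solution $S(t)g$, which is smooth for $t>0$. We have $S(t)0=0$, and $S(t+s)g=S(t)S(s)g$ whenever the right hand side is defined. For two such data $g,\tilde g$, the difference $d(t)=S(t)\tilde g-S(t)g$ satisfies
\begin{gather}
\|\partial_z^jd(t)\|_\infty\le Ct^{-j/2}\|\tilde g-g\|_\infty\qquad(0\le j\le4),\label{eq:KL1}\\
\|d(t)-e^{tB\partial_z^2}(\tilde g-g)\|_\infty\le C\big(\|g\|_\infty+\|\tilde g\|_\infty\big)\|\tilde g-g\|_\infty .\label{eq:KL2}
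\end{gather}
If $g$ vanishes at infinity, then so does $S(t)g$, and $\|S(t)g\|_\infty\to0$ as $t\to\infty$.
\end{Lemma}
\begin{proof}
Define the scale invariant quantities
\begin{gather*}
[F]=\sup_{z_0,\ \rho>0}\frac1\rho\int_0^{\rho^2}\!\!\int_{z_0-\rho}^{z_0+\rho}|F|\,dz\,dt,\\
\|p\|_{\mathcal X}=\big[|p_z|^2\big]^{1/2}+\sum_{j=0}^4\sup_tt^{j/2}\|\partial_z^jp\|_\infty,\qquad
\|F\|_{\mathcal Y}=[F]+\sum_{j=0}^3\sup_tt^{1+j/2}\|\partial_z^jF\|_\infty .
\end{gather*}
Clearly $\|Q(p_z,\tilde p_z)\|_{\mathcal Y}\le C\|p\|_{\mathcal X}\|\tilde p\|_{\mathcal X}$. We claim that
\[ p(t)=e^{tB\partial_z^2}g+\int_0^te^{(t-s)B\partial_z^2}F(s)\,ds\quad\text{satisfies}\quad\|p\|_{\mathcal X}\le C\big(\|g\|_\infty+\|F\|_{\mathcal Y}\big). \]
By scaling it suffices to consider $t=1$ and $\rho=1$. For $s\le\frac12$ the kernel and its derivatives are bounded by $C(1+|z|)^{-2}$. So this range of $s$ contributes at most $C[F]$ to $\partial_z^jp(1)$, and $g$ contributes at most $C\|g\|_\infty$. For $s\ge\frac12$ we let at most one derivative act on the kernel and the others on $F$, and we use that $(1-s)^{-1/2}$ is integrable. This bounds the supremum norms. Next let $\chi_1(z)$ be a cutoff function for $[z_0-1,z_0+1]$. We test $p_t=Bp_{zz}+F$ with $\chi_1^2p$ and use \eqref{eq:coerc} to obtain
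\[ \int_0^1\!\!\int\chi_1^2|p_z|^2\le C\sup|p|^2+C[F]\sup|p| . \]
This proves the claim.

So for small $g$ the integral form of \eqref{eq:fil} is a contraction on a fixed small ball in $\mathcal X$. Its fixed point satisfies $\|S(\cdot)g\|_{\mathcal X}\le C\|g\|_\infty$ and $\|d\|_{\mathcal X}\le C\|\tilde g-g\|_\infty$. This is \eqref{eq:KL1}, and inserting it into the integral equation gives \eqref{eq:KL2}. A forward shift in time increases the $\mathcal X$-norm at most by a fixed factor. Hence the semigroup property follows from the uniqueness of the fixed point.

Finally let $p=S(\cdot)g$, fix $z_0$ and $t$, and put $\varrho(z)=t^{-1/2}e^{-|z-z_0|/\sqrt t}$. Since $p$ is small, \eqref{eq:coerc} gives
\[ \frac d{ds}\int\varrho|p|^2\le-\theta\int\varrho|p_z|^2+\frac C{\sqrt t}\int\varrho|p||p_z|\le\frac Ct\int\varrho|p|^2 . \]
As $|p|\le1$ and $|p_z(t)|\le t^{-1/2}$, we conclude that
\[ |p(z_0,t)|^3\le C\int\varrho|p(t)|^2\le C\int\varrho|g|^2 . \]
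If $g$ vanishes at infinity, then the right hand side tends to $0$ as $|z_0|\to\infty$, and also uniformly in $z_0$ as $t\to\infty$.
\end{proof}

\subsection{Final argument}
\begin{proof}[Proof of Theorem \ref{Thm:fil}]
We will choose $\tau$ large and then $\delta_{fil}\le\tau^{-3/2}$ small. Note that $\eps\le\delta_{fil}$. Start with $p^0=0$. As long as $t_n<t_*$, define
\[ w^n=u-\cU[p^n],\qquad w_n=w^n(t_n),\qquad p^{n+1}(t)=S(t-t_n)\big(p^n(t_n)+\pi w_n\big). \]
We prove by induction that
\begin{equation}\label{eq:ind2}
\|w_n\|_\eta\le\mu_n:=\eps(n+1)^{-3/2}.
\end{equation}
This is clear for $n=0$. Assume that it holds up to $n$. By \eqref{eq:KL1} we obtain successively for $i=0,\dots,n$
\begin{equation}\label{eq:incr}
\|\partial_z^j(p^{i+1}-p^i)(t)\|_\infty\le C(t-t_i)^{-j/2}\mu_i\qquad(t>t_i,\ 0\le j\le4).
\end{equation}
The $\mu_i$ are summable, so at each stage the data are bounded by $C\eps\le\eps_1$, and Lemma \ref{Lem:KL} does apply. Summing over $i<n$, we find for $t\ge t_n$
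\begin{equation}\label{eq:derp}
\|\partial_z^jp^n(t)\|_\infty\le C\eps\tau^{-j/2}\sum_{i<n}(n-i)^{-j/2}(i+1)^{-3/2}\le C\eps\,t_{n+1}^{-\min\{j,3\}/2}.
\end{equation}
Hence for $p=p^n$ the right hand side of \eqref{eq:w} has weighted norm at most
\[ C\delta_{fil}\|w^n\|_\eta+C\eps\,t_{n+1}^{-3/2}\le C\tau^{-3/2}\big(\|w^n\|_\eta+\mu_n\big). \]
For large $\tau$, Duhamel's formula and Lemma \ref{Lem:corelin} give
\begin{equation}\label{eq:block2}
\|w^n(t)\|_\eta\le C\mu_n\qquad\text{for }t\in[t_n,t_{n+1}]\cap[0,t_*).
\end{equation}
If $t_{n+1}<t_*$, then they also give
\[ \|w^n(t_{n+1})-\Phi(0)e^{\tau B\partial_z^2}\pi w_n\|_\eta\le C\tau^{-1/2}\mu_n . \]
Let $d=(p^{n+1}-p^n)(t_{n+1})$. By \eqref{eq:KL2} we have $\|d-e^{\tau B\partial_z^2}\pi w_n\|_\infty\le C\eps\mu_n$. By \eqref{eq:incr}, at time $t_{n+1}$,
\[ \|\cU[p^{n+1}]-\cU[p^n]-\Phi(0)d\|_\eta\le C\big(\eps\|d\|_\infty+\|d_z\|_\infty+\|d_{zz}\|_\infty\big)\le C\tau^{-1/2}\mu_n . \]
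These three estimates yield $\|w_{n+1}\|_\eta\le C\tau^{-1/2}\mu_n$. For large $\tau$ this is at most $2^{-3/2}\mu_n\le\mu_{n+1}$, which proves \eqref{eq:ind2}.

Now fix $\tau$ and put $p=p^n$ on $[t_n,t_{n+1})$. The bounds on $\partial_z^jp$ are \eqref{eq:derp}. Together with \eqref{eq:block2} they give
\[ \|u-u_p\|_\eta\le\|Z\|_\eta+\|w^n\|_\eta\le C\eps(1+t)^{-1}. \]
Since $|u_p-u_*|\le C|p|$, we also get $\|u-u_*\|_\eta\le C\eps$. If $t_*=\infty$, then by \eqref{eq:incr}
\[ |p-p^n|\le C\sum_{i\ge n}\mu_i\le C\eps(n+1)^{-1/2}\qquad\text{on }\IR\times[t_n,\infty). \]
As $p^n$ solves \eqref{eq:fil}, this completes assertion (b).

Finally let $u(0)-u_*(0)$ decay along the axis. Then so does $u(t)-u_*(t)$, by \eqref{eq:gauss}. By induction, Lemma \ref{Lem:KL} and interpolation, the functions $\partial_z^jp^n(t_n)$ for $j\le2$ and $z\mapsto\|w_n(\cdot,z)\|_\eta$ vanish at infinity. So $\|p^n(t)\|_\infty\to0$ as $t\to\infty$, for each $n$. By the last display $\|p(t)\|_\infty\to0$, and hence $\|u(t)-u_*(t)\|_\eta\to0$.
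\end{proof}

\section{The flow on the whole space}\label{sec:whole}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
The system \eqref{eq:RD} has a unique local solution for bounded continuous data. It lies in $C_b^\infty$ at positive times and can be continued as long as it stays bounded. If $\eps_0$ is small, then by \eqref{eq:gauss} it exists on $[0,T]$ and satisfies $\|u-u_*\|_\infty\le C\eps$ there. On $[0,T)$ we take $p=0$. Since $u_*$ is $T$-periodic, we may restart at time $T$ and so assume that $u_0\in C_b^\infty$.

Let $\delta=\min\{\delta_{far},\delta_{fil}\}$ and $\eps_0<\delta$. Let $[0,t_*)$ be the maximal interval on which $u$ exists and $\|u-u_*\|_\infty\le\delta$. On this interval Theorem \ref{Thm:fil} gives $\|u-u_*\|_\eta\le C_{fil}\,\eps$. Then Theorem \ref{Thm:far} gives
\[ \|u-u_*\|_\infty\le C_{far}\max\{1,C_{fil}\}\,\eps . \]
If $\eps_0$ is small, the right hand side is at most $\delta/2$. By continuity $t_*=\infty$, and (a) is proved. Assertion (b) is now part of Theorem \ref{Thm:fil}. Under the hypothesis of (c), Theorem \ref{Thm:fil} shows that $\|u-u_*\|_\eta\to0$, and the second part of Theorem \ref{Thm:far} turns this into uniform convergence.
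\end{proof}

\end{document}
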